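\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent\textbf{Proof:\ }}
\def\cbdu{\par{\raggedleft$\Box$\par}}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lap}{\lessapprox}

\begin{document}

\title[2D EMHD without resistivity]{Global existence and scattering of 2D electron MHD without resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the electron magnetohydrodynamics (MHD) in two dimensional geometry, near a uniform in-plane magnetic field. We prove that small, smooth and localized perturbations generate global solutions when the resistivity is zero. The solutions decay at almost the linear rate $t^{-5/6}$ and scatter to linear whistler waves. The same smallness condition gives global existence for every resistivity in $[0,1]$, and the vanishing resistivity limit holds uniformly in time.

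\bigskip

CLASSIFICATION CODE: 35Q35, 35B34, 35B40, 76E25, 76W05.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

On scales at which the ions of a plasma are at rest, the magnetic field $B$ obeys the electron magnetohydrodynamics (MHD) system
\begin{equation}\label{emhd}
B_t+\nabla\times((\nabla\times B)\times B)=\mu\Delta B,\qquad \nabla\cdot B=0,
\end{equation}
where $\mu\ge0$ is the resistivity. In two dimensional geometry $B=(a_y,-a_x,b)$, with $a$ and $b$ depending on $t$ and $z=(x,y)\in\R^2$, and (\ref{emhd}) becomes
\begin{equation}\label{emhd2}
\begin{split}
a_t+(a_yb_x-a_xb_y)&=\mu\Delta a,\\
b_t-(a_y\Delta a_x-a_x\Delta a_y)&=\mu\Delta b.
\end{split}
\end{equation}

Most of the mathematical theory uses the resistivity to control the Hall term. Weak solutions were constructed in \cite{ADFL}. Smooth solutions exist locally, and globally for data which are small compared with $\mu$, see \cite{CDL}; for a refinement in 2D see \cite{BKS}. In collisionless plasmas, however, the resistivity is negligible. For $\mu=0$, Jeong and Oh \cite{JO1} proved ill-posedness near degenerate steady states, including $B=0$, see also \cite{Dai2}. Thus a background field is needed. Dai \cite{Dai} proved global existence near the steady state $(a^*,b^*)=(y,0)$, that is $B^*=(1,0,0)$, when the resistivity is removed from the first equation of (\ref{emhd2}) and kept in the second. Jeong and Oh \cite{JO2} later proved local in time well-posedness for $\mu=0$ near a uniform field in $\R^3$. In this paper we show that the steady state of \cite{Dai} is globally stable with no resistivity at all.

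Let $\psi=a-y$ and $\beta=B-B^*=(\psi_y,-\psi_x,b)$. Then
\begin{equation}\label{pert}
\beta_t+\partial_x\nabla\times\beta-\mu\Delta\beta=(\nabla\times\beta)\cdot\nabla\beta-\beta\cdot\nabla(\nabla\times\beta).
\end{equation}
For $\mu=0$ the linearized system conserves the $L^2$ norm. Its solutions are whistler waves, with dispersion relation $\pm\omega(\xi)$, where
\[\omega(\xi)=\xi_1|\xi|.\]
Their group velocities fill a cone of half angle $\arcsin\frac13$ around $B^*$ \cite{St}. The boundary of the cone is a caustic, and the sharp decay rate is only $t^{-5/6}$ \cite{HLRRW}. There are therefore three obstacles. The nonlinearity is quadratic, while the decay is slower than $t^{-1}$. Three-wave resonances occur on hypersurfaces, so a normal form cannot remove the quadratic terms. Finally, the equation is quasi-linear of second order, and the usual energy estimate loses a derivative.

\subsection{Main results}

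\begin{Theorem}\label{thm-main}
For every $\kappa>0$ there exist an integer $N_1\ge100$ and constants $\eps_0,C>0$ with the following property. Let $0\le\mu\le1$, and let $\beta_0:\R^2\to\R^3$ be divergence free with
\[\eps:=\|\beta_0\|_{H^{3N_1}}+\|\la z\ra^{100}\beta_0\|_{L^2}\le\eps_0.\]
Then (\ref{pert}) has a unique global solution $\beta=\beta^\mu\in C([0,\infty);H^{N_1})$ with data $\beta_0$, and\\
(i) $\|\beta(t)\|_{H^{N_1}}\le C\eps$ for all $t\ge0$;\\
(ii) $\|\beta(t)\|_{W^{3,\infty}}\le C\eps(1+t)^{-\frac56+\kappa}$ for all $t\ge0$;\\
(iii) if $\mu=0$, there is a divergence free $\beta_\infty\in H^{N_1}$ such that
\[\|\beta(t)-e^{-t\partial_x\nabla\times}\beta_\infty\|_{L^2}\le C\eps^2(1+t)^{-\frac35};\]
(iv) $\sup_{t\ge0}\|\beta^\mu(t)-\beta^0(t)\|_{L^\infty}\to0$ as $\mu\to0$.
\end{Theorem}

\begin{Remark}
(1) To our knowledge this is the first global stability theorem for (\ref{emhd2}) with $\mu=0$. No symmetry or vanishing moment is assumed. The current stays small and $a_y\ge\frac12$ for all time, so no current sheet, null point or magnetic island ever forms.

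(2) By rescaling $B$ and $t$, a perturbation $\beta_0$ of any finite size $\eps$ of the field $(B_0,0,0)$ generates a global smooth solution as soon as $B_0\ge\max(\mu,\eps/\eps_0)$. In particular the perturbation may be arbitrarily large compared with the resistivity.

(3) The exponent $\frac56$ in (ii) is that of the linear flow. The regularity and the weight have not been optimized. Global regularity of (\ref{emhd2}) for general large data is not addressed here.
\end{Remark}

The proof uses normal forms \cite{Sh} and the space-time resonance method \cite{GMS,GNT}, together with two further ingredients. First, every ray spends only a small fraction of the time in resonance with a localized wave. This gives a power gain in a trilinear estimate, which we formulate in the spaces of Bourgain \cite{Bo}. The idea of compensating $t^{-5/6}$ decay by a nondegeneracy of the resonant set is due to Deng, Ionescu, Pausader and Pusateri \cite{DIPP}, who implemented it for water waves by different means. Second, we recover the lost derivative by local smoothing, in the spirit of \cite{Doi,KPV} and of the use of the velocity cone in \cite{JO2}. To make this work for all time, we use weights which increase across the two caustic lines and move with the solution, somewhat like the ghost weight of \cite{Al}.

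Section \ref{sec-pre} contains the notations and the geometry of the interactions. Theorem \ref{thm-main} is proved in Section \ref{sec-proof}, except for two lemmas. The trilinear estimate is established in Section \ref{sec-aux}, and the weights are constructed in Section \ref{sec-app}.

\section{Preliminaries}\label{sec-pre}

\subsection{Notations}
Let $c_0\in(0,\frac1{100}]$ be the absolute constant of Lemma \ref{le-tri}. We choose, in this order,
\[0<\sigma\le\min(\kappa/2,\,c_0/100),\qquad 0<\delta\ll\sigma,\qquad N_1\ge10^4/\delta,\qquad N=3N_1,\]
and finally $\eps_0$. Constants in $\lesssim$ may depend on $\sigma,\delta,N_1$, but never on $\mu$ or on time. We work at times $t\sim T$, where $T\ge1$ is dyadic. We write $A\lap A'$ if $A\lesssim T^{C\delta}A'$ for an absolute constant $C$. Powers of $\log T$ are absorbed in this notation. We set $\Lambda=|\nabla|$, $\cD=\partial_t-\mu\Delta$, $\|\cdot\|_p=\|\cdot\|_{L^p(\R^2)}$ and $\eta\wedge\zeta=\eta_1\zeta_2-\eta_2\zeta_1$.

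\subsection{Littlewood-Paley decomposition and symbols}
Let $\chi$ be a smooth radial function, on $\R$ or $\R^2$, equal to $1$ on the unit ball and supported in its double. For $\lambda\in2^{\mathbb Z}$ let $P_\lambda$ be the Littlewood-Paley projection to $|\xi|\sim\lambda$, and $\widetilde P_\lambda$ a slightly wider one. We put $P=\chi(D/T^\delta)$. Define $X$ by $\widehat{XF}=\nabla\widehat F$, and
\[\|F\|_Z=\|\Lambda^{\frac13}XF\|_2+\|\Lambda^{-\frac23}F\|_2.\]
For $F\in L^2$ the first term controls the second, by Hardy's inequality. We have
\begin{equation}\label{Z}
\|\la\lambda z\ra\widetilde P_\lambda F\|_2\lesssim\lambda^{\frac23}\|F\|_Z,\qquad \|e^{\tau\Delta}F\|_Z\lesssim\|F\|_Z\quad(\tau\ge0).
\end{equation}

In bilinear expressions $\xi=\eta+\zeta$, $|\xi|\sim\lambda_0$, $|\eta|\sim\lambda_1$, $|\zeta|\sim\lambda_2$, and $\ell$, $L$ are the smallest and the largest of the $\lambda_i$.

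\begin{Definition}
A function $m(\eta,\zeta)$ is a symbol of size $A=A(\lambda_0,\lambda_1,\lambda_2)$ if on each dyadic region it is $O(A)$ with all its derivatives, as a function of the smallest frequency divided by $\ell$ and of another frequency divided by $L$.
\end{Definition}

Sizes multiply. If $\lambda_1\lesssim\lambda_2$, then $\nabla_\xi$ at fixed $\eta$ divides the size by $\lambda_0$, and $\nabla_\eta$ at fixed $\xi$ divides it by $\lambda_1$. On a dyadic region a Fourier series gives
\begin{equation}\label{series}
m=\sum_k a_ke^{i(z_k\cdot\xi+z_k'\cdot\zeta)},\qquad\sum_k|a_k|\lesssim A.
\end{equation}
Hence the corresponding bilinear multiplier obeys H\"older's inequality with constant $O(A)$.

\subsection{Diagonalization}
We use the helical decomposition, as in \cite{Wa,JO2}. For $s=\pm$ let $u_s=b+s\Lambda\psi$ and $\omega_s=s\omega$. The vectors $u=(u_+,u_-)$ and $\beta$ are obtained from each other by smooth homogeneous multipliers of order zero. Let $S(t)$ act as $e^{-it\omega_s(D)}$ on the component $s$, and let $f=S(-t)u$ be the profile. For signs $s_0,s_1,s_2$ put $r_0=s_0|\xi|$, $r_1=s_1|\eta|$, $r_2=s_2|\zeta|$, $v_s=\nabla\omega_s$ and
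\begin{gather*}
\Phi=\omega_{s_0}(\xi)-\omega_{s_1}(\eta)-\omega_{s_2}(\zeta),\qquad \Phi_\mu=\Phi-2i\mu\,\eta\cdot\zeta,\\
\Xi=\nabla_\eta\Phi=v_{s_2}(\zeta)-v_{s_1}(\eta),\qquad \nabla_\xi\Phi=v_{s_0}(\xi)-v_{s_2}(\zeta).
\end{gather*}
With the Fourier transform normalized so that products become convolutions, set
\[\widehat{\cB_m(F,G)}_{s_0}(\xi)=\sum_{s_1,s_2}\int e^{it\Phi}m\,\widehat F_{s_1}(\eta)\widehat G_{s_2}(\zeta)\,d\eta.\]
Thus $S(t)\cB_m(F,G)$ is the bilinear multiplier $m$ applied to $S(t)F$ and $S(t)G$.

Substituting $\widehat b=\frac12\sum\widehat u_s$ and $\widehat\psi=\frac12\sum\widehat u_s/(s|\xi|)$ in (\ref{emhd2}) gives the quadratic symbol $\frac14(\eta\wedge\zeta)(r_0/r_2-r_2/r_1)$. After symmetrization we obtain
\begin{equation}\label{profile}
\cD f=\cB_c(f,f),\qquad c=(r_1-r_2)d,\qquad d=\chi_0\,\frac{(\eta\wedge\zeta)(r_0+r_1+r_2)}{4r_1r_2}.
\end{equation}
Here $\chi_0$ is a smooth function of $|\eta|/|\zeta|$ which vanishes for $|\eta|\ge2|\zeta|$ and satisfies $\chi_0(\eta,\zeta)+\chi_0(\zeta,\eta)=1$. We claim that
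\begin{equation}\label{sizes}
d,\quad c,\quad d\,\nabla_\xi\Phi\qquad\text{have sizes}\qquad\lambda_0,\quad\lambda_0^2,\quad\lambda_0\lambda_1.
\end{equation}
The first follows from $\eta\wedge\zeta=\eta\wedge\xi$. If $\lambda_0\ll L$, one of $r_1-r_2$ and $r_0+r_1+r_2$ has size $\lambda_0$. If $\lambda_1\ll L$, one of $\nabla_\xi\Phi$ and $r_0+r_1+r_2$ has size $\lambda_1$. The other cases are immediate.

Differentiation in time and integration by parts in $\eta$ give
\begin{align}
\cB_{i\Phi_\mu m}(f,f)&=\cD\cB_m(f,f)-\cB_m(\cD f,f)-\cB_m(f,\cD f),\label{ibp-t}\\
it\cB_{m\cdot\Xi}(f,f)&=\cB_m(f,Xf)-\cB_m(Xf,f)-\cB_{\nabla_\eta\cdot m}(f,f).\label{ibp-x}
\end{align}

\subsection{Geometry of the interactions}
The velocity
\[v(\xi)=\nabla\omega=|\xi|^{-1}(2\xi_1^2+\xi_2^2,\ \xi_1\xi_2)\]
is even and Lipschitz. Its first component is at least $|\xi|$, and $|v|\le2|\xi|$. Define
\[\theta_\pm(\xi)=\frac{\sqrt2\,\xi_1\mp\xi_2}{\sqrt3\,|\xi|},\qquad\Theta=\theta_+\theta_-,\qquad n_\pm=\tfrac13(1,\mp2\sqrt2).\]
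Direct computation shows
\begin{equation}\label{cone}
n_\pm\cdot v(\xi)=|\xi|\,\theta_\pm(\xi)^2,\qquad\det\nabla^2\omega=3\Theta.
\end{equation}
We call $\{\theta_\pm=0\}$ the critical lines. On them the kernel of $\nabla^2\omega$ is spanned by $n_\pm$.

\begin{Lemma}\label{le-geo}
Let $\xi,\eta,\zeta\neq0$.\\
(a) The map $v$ is at most four-to-one. If $\Phi=0$ and $\Xi=0$, then $s_1=s_2$, $\eta=\zeta$ and $\eta_1=0$.\\
(b) There is a small absolute $\theta_0>0$ such that $|\Phi|\gtrsim\ell L$ whenever $|\theta_\iota|\le4\theta_0$ at $\xi$, $\eta$ and $\zeta$, for the same sign $\iota$.
\end{Lemma}
\pf
(a) If $\Xi=0$, then $s_1=s_2$ and $v(\eta)=v(\zeta)$. Equality of the slopes reads
\[(\eta\wedge\zeta)(\eta_2\zeta_2-2\eta_1\zeta_1)=0,\]
which gives the multiplicity bound. If $\eta\wedge\zeta=0$, then $\zeta=\eta$ since $\xi\ne0$, and $\Phi=(4s_0-2s_1)\omega(\eta)$ vanishes only for $\eta_1=0$. Otherwise $\eta\cdot\zeta=3\eta_1\zeta_1$, and we show that $|\omega(\eta)+\omega(\zeta)|<|\omega(\xi)|$.

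If $\eta_1\zeta_1\ge0$, this follows from $|\xi|>\max(|\eta|,|\zeta|)$ and $|\xi_1|=|\eta_1|+|\zeta_1|>0$. If $\eta_1\zeta_1<0$, let $w=\eta_2^2/\eta_1^2\in(0,\infty)\setminus\{2\}$. After a dilation,
\[|\eta|=2(1+w),\quad|\zeta|=w+4,\quad|\eta_1|=2\sqrt{1+w},\quad|\zeta_1|=\sqrt{w(w+4)}.\]
Put $Y=w^2+2w+4$ and $Y'=|\eta_1\zeta_1|>0$, so that $Y^2-Y'^2=(w^2-4)^2$. Then
\[\frac{|\omega(\eta)+\omega(\zeta)|}{|\xi_1|}=\frac{Y-Y'}{w+2}<|w-2|=\big||\eta|-|\zeta|\big|\le|\xi|.\]

(b) Two of the vectors $-\xi,\eta,\zeta$, say $k$ and $k'$, point in almost the same direction, and the third is $-(k+k')$. Therefore
\[|\Phi|\ge|k_1|(|k+k'|-|k|)+|k_1'|(|k+k'|-|k'|)\gtrsim|k||k'|.\]
\cbdu

We call a symbol \emph{null} if it equals $\Theta(\eta)a_1+\Theta(\zeta)a_2$, where $a_1,a_2$ have size $L^2$ and are supported in $\lambda_1\sim\lambda_2$.

\begin{Lemma}\label{le-div}
There are symbols $\alpha$ and $\alpha'$, of sizes $\lambda_0^{-1}$ and $L\lambda_0^{-1}$, such that
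\[r_1-r_2=\alpha\Phi_\mu+\alpha'\cdot\Xi.\]
Moreover $\alpha$ is supported in $\lambda_1\sim\lambda_2$, and $d\alpha\Phi_\mu$ and $|\xi|d\alpha\nabla_\xi\Phi$ are null. All bounds are uniform in $\mu\in[0,1]$.
\end{Lemma}
\pf
We use a homogeneous partition of unity. If $s_1\ne s_2$, or if $|\eta|$ and $|\zeta|$ are not comparable, then $|\Xi|\gtrsim L$. We take $\alpha=0$ and $\alpha'=(r_1-r_2)\Xi/|\Xi|^2$.

Let $s_1=s_2=s$ and $\lambda_0\ll L$. Then $r_1-r_2$ and $\Xi$ have size $\lambda_0$. Put $k=\eta-\xi/2$. Since $\omega$ is odd and $\nabla^2\omega(k)k=v(k)$, Taylor's formula gives
\[\Xi=-\nabla^2\omega_s(k)\xi+O(\lambda_0^3L^{-2}),\qquad\Phi-k\cdot\Xi=\omega_{s_0}(\xi)+O(\lambda_0^3L^{-1}),\]
in the sense of symbols. Where $|\xi_1|\le|\xi|/5$, the direction of $\xi$ is away from $\pm n_+$ and $\pm n_-$. Then $|\Xi|\gtrsim\lambda_0$ and we use the previous formula. Where $|\xi_1|\ge|\xi|/10$, the symbol $G=\Phi_\mu-k\cdot\Xi$ has size and modulus comparable to $\lambda_0^2+\mu L^2$. We take $\alpha=(r_1-r_2)/G$ and $\alpha'=-\alpha k$. Note that $\alpha\Phi_\mu=r_1-r_2-\alpha'\cdot\Xi$ has size $L$.

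The remaining region is compact modulo dilations. Near a point with $\Xi\ne0$ we divide by $\Xi$. Near a point with $\Xi=0$ and $\Phi\ne0$ we divide by $\Phi_\mu$. By Lemma \ref{le-geo}, any other point has $\eta=\zeta$ and $\eta_1=0$. There $\nabla^2\omega$ is invertible, so $\zeta-\eta$, and hence $r_1-r_2$, is locally a smooth linear combination of the components of $\Xi$.

On the support of $\alpha$, the vectors $\eta$ and $\zeta$ are not close to different critical lines. Near a pair of directions on the same critical line, $\Theta(\eta)$ and $\Theta(\zeta)$ are coordinates on $\mathbb S^1\times\mathbb S^1$, and $\eta\wedge\zeta$ vanishes at their origin. Hence on the support of $\alpha$ the quotient $(\eta\wedge\zeta)/(|\eta||\zeta|)$ is a combination of $\Theta(\eta)$ and $\Theta(\zeta)$ with coefficients smooth in the two directions. The other factors of $d\alpha\Phi_\mu$ and of $|\xi|d\alpha\nabla_\xi\Phi$ have total size $L^2$.
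\cbdu

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

\subsection{Estimates for the linearized system}

Let $T/2\le t\le3T$. We split $P_\lambda=\sum_\vartheta P_{\lambda,\vartheta}$ according to the angle $\vartheta$ to the critical lines, where $\vartheta$ is dyadic and $\min(1,(T\lambda^2)^{-1/3})\lesssim\vartheta\le1$. A piece with $\vartheta\le\theta_0/4$ is attached to one line $\{\theta_\iota=0\}$. Its cutoff is a smooth function of the linear form $|\xi|\theta_\iota/(\lambda\vartheta)$, and it localizes to $|\theta_\iota|\sim\vartheta$, or to $|\theta_\iota|\lesssim\vartheta$ for the smallest $\vartheta$. The rest of $P_\lambda$ is one piece with $\vartheta=1$, regarded as attached to both lines.

\begin{Lemma}\label{le-decay}
Let $T^{-10}\le\lambda\lesssim T^\delta$. Then
\begin{equation}\label{kernel}
\|S(t)P_{\lambda,\vartheta}F\|_\infty\lesssim\min(\lambda^2,T^{-1}\vartheta^{-\frac12})\|F\|_1.
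\end{equation}
The kernel of $S(t)P_{\lambda,\vartheta}$ decays faster than any power of $T$ and of the distance outside each of the slabs
\begin{equation}\label{slab}
|x|\lesssim T\lambda+T^\delta(\lambda\vartheta)^{-1},\qquad|n_\iota\cdot z|\lesssim T\lambda\vartheta^2+T^\delta(\lambda\vartheta)^{-1}.
\end{equation}
Moreover,
\begin{equation}\label{lin-decay}
\begin{gathered}
\|S(t)P_\lambda F\|_\infty\lap T^{-\frac56}\|F\|_Z,\qquad\|\Theta(D)S(t)P_\lambda F\|_\infty\lap T^{-1}\lambda^{-\frac13}\|F\|_Z,\\
\|S(t)P_\lambda F\|_4\lap T^{-\frac12}\|F\|_2^{\frac14}\|F\|_Z^{\frac34}.
\end{gathered}
\end{equation}
\end{Lemma}
\pf
The bound $\lambda^2$ is trivial. For the other bound in (\ref{kernel}) we rescale to $\lambda=1$ and $t\gg1$. Away from the critical lines it is the stationary phase estimate. Near a critical line use orthonormal coordinates $(p,q)$, with $p$ along the line. There $\partial_p^2\omega\ne0$, because $\xi\cdot\nabla^2\omega\,\xi=2\omega$. Stationary phase in $p$ gives $t^{-1/2}$ times an integral in $q$ with an amplitude of bounded variation. The second derivative of the new phase has modulus $t|\det\nabla^2\omega/\partial_p^2\omega|\sim t|q|$. Van der Corput's lemma gives the factor $(t\vartheta)^{-1/2}$. For the smallest $\vartheta$, the length $\vartheta\sim(t\vartheta)^{-1/2}$ of the interval does. Inserting $\Theta$ gains a further factor $\vartheta$.

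Integration by parts in the directions $(1,0)$ and $n_\iota$ gives (\ref{slab}). For the latter we use (\ref{cone}), which yields $|(n_\iota\cdot\nabla)^k\omega|\lesssim\lambda\vartheta^2(\lambda\vartheta)^{1-k}$.

Let $F_j$, $j\ge0$, be the restriction of $\widetilde P_\lambda F$ to $\la\lambda z\ra\sim2^j$. By (\ref{Z}), $\|F_j\|_2\lesssim\min(\|F\|_2,2^{-j}\lambda^{2/3}\|F\|_Z)$. By (\ref{kernel}) and Bernstein's inequality, in two variables and in one variable respectively,
\begin{align*}
\|S(t)P_{\lambda,\vartheta}F_j\|_\infty&\lesssim\min(T^{-1}\vartheta^{-\frac12}\lambda^{-1}2^j,\lambda)\|F_j\|_2,\\
\|S(t)P_{\lambda,\vartheta}F_j\|_2&\lesssim(\vartheta2^j)^{\frac12}\|F_j\|_2.
\end{align*}
Summing the first bound gives the first line of (\ref{lin-decay}); for $T\lambda^2\le1$ we use $\lambda^{5/3}\le T^{-5/6}$. The two bounds together control the $L^4$ norm by $T^{-1/2}\lambda^{-1/2}2^{3j/4}\|F_j\|_2$, and summation gives the second line.
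\cbdu

We also use three standard estimates. Let $U,U'$ be free scalar waves with data of norm $1$ in $L^2$ and frequencies $\lambda,\lambda'$. Then
\begin{equation}\label{free}
\begin{gathered}
\|U\|_{L^{5/2}_tL^\infty_z}\lesssim\lambda^{\frac15},\qquad\|UU'\|_{L^2_{t,z}}\lesssim(\lambda/\lambda')^{\frac12}\quad\text{if }\lambda\ll\lambda',\\
\|U\|_{L^2(\R\times\{|n\cdot z|\le R\})}\lesssim(R/\lambda)^{\frac12}.
\end{gathered}
\end{equation}
In the last one either $n=(1,0)$, or $n=n_\iota$ and $|\theta_\iota|\gtrsim1$ on the spectrum of $U$. The first estimate follows from Bernstein's inequality and the $\dot H^{4/25}\to L^{5/2}_tL^{50}_z$ Strichartz estimate of \cite[Theorem 1.1]{HLRRW}. The other two follow from Plancherel's theorem, on taking the time frequency as a new variable. The Jacobian is the first component of the difference of the velocities in the second estimate, and $n\cdot v$ in the third.

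Let $I=[T,T']\subset[T,2T]$. For $h:I\to L^2$ define
\[\|h\|_\pm^2=\inf\sum_{k\in\mathbb Z}\la k\ra^{1\pm2\delta}\|h_k\|_2^2,\qquad\|F\|_*=\sup_{\|w\|_-\le1}\Big|\int_I\la F,w\ra\,dt\Big|,\]
where the infimum is over all representations $h=\sum e^{ikt/T}h_k$ on $I$. These are Sobolev norms in $t/T$. We have $\sup_I\|h\|_2\lesssim\|h\|_+$ and $\|F\|_*\lesssim T\sup_I\|F\|_2$. By summation in $k$, (\ref{free}) extends to functions $S(t)h(t)$ with $\|h\|_+\le1$.

\begin{Lemma}\label{le-duh}
If $h,F,G$ have frequencies $\lesssim T^\delta$ and $\cD h=F+\mu^{1/2}\Lambda G$ on $I$, then
\[\|h\|_+\lap\|h(T)\|_2+\|F\|_*+\|G\|_{L^2(I;L^2)}.\]
\end{Lemma}
\pf
Fix $\xi$, and put $\tau=t/T$ and $a=\mu T|\xi|^2\lesssim T^2$. The function $e^{-a|\tau-1|}$ has norm $O(\la a\ra^\delta)$ in $H^{1/2+\delta}_{loc}$, which handles the data. Extend the sources by zero. After conjugation by $e^\tau$, the Duhamel operator is the multiplier $(i\nu+a+1)^{-1}$ in the variable $\nu$ dual to $\tau$. It gains one derivative, and $\la\nu\ra^{1/2+\delta}a^{1/2}|i\nu+a+1|^{-1}\lesssim\la a\ra^\delta$.
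\cbdu

The following estimate is proved in Section \ref{sec-aux}. Lemma \ref{le-decay} alone would give $T^{1/6}$ in place of $T^{-c_0}$.

\begin{Lemma}\label{le-tri}
There is an absolute constant $c_0\in(0,\frac1{100}]$ with the following property. Let $m$ be a symbol of size $L^{5/3}\min(\lambda_0,\lambda_2)^{1/3}$ which vanishes on $\{\eta_1=\zeta_1=0\}$. If $F$ is independent of time and $h$ has frequencies $\lesssim T^\delta$, then
\[\|P\cB_m(F,h)\|_*\lap T^{-c_0}\|F\|_Z\|h\|_+.\]
\end{Lemma}

\subsection{Decay estimates for the nonlinear system}

Until Section \ref{sec-finish} we assume $0<\mu\le1$. The energy method of \cite{CDL}, which applies without change to fields independent of the third variable, gives a local solution in $C_tH^N\cap L^2_tH^{N+1}$. It continues as long as its $H^N$ norm is bounded, and $\|\beta(t)\|_2\le\eps$. Let $\eps\le\eps_1\ll1$, and assume for $0\le t'\le t\le T_*$ that
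\begin{equation}\label{boot}
\|\beta(t)\|_{H^{N_1}}+\la t\ra^{-\sigma}\|f(t)\|_Z+\la t'\ra^{0.61}\|f(t)-e^{\mu(t-t')\Delta}f(t')\|_2\le\eps_1.
\end{equation}
All times below lie in $[0,T_*]$. We shall improve $\eps_1$ to $C\eps_2$, where $\eps_2=(\eps\eps_1)^{1/2}+\eps_1^2$.

\begin{Lemma}\label{le-weight}
For $k=2,100$ we have $\|\la z\ra^k\beta(t)\|_2\lesssim\eps_2\la t\ra^k$. Consequently $\|f(t)\|_Z\lesssim\eps_2\la t\ra^2$, and
\begin{equation}\label{high}
\|P_\lambda f(t)\|_2+\|P_\lambda Xf(t)\|_2\lesssim\eps_2\la t\ra\lambda^{-N_1/4},\qquad\lambda\gtrsim1.
\end{equation}
\end{Lemma}
\pf
With $J=\nabla\times\beta$ we have the local energy identity
\[\tfrac12\partial_t|\beta|^2+\nabla\cdot((J\times B)\times\beta)=\mu\beta\cdot\Delta\beta.\]
Testing it with bounded weights and using $\mu>0$ shows that $Y=\|\la z\ra^k\beta\|_2$ stays finite. Since $|B|\lesssim1$, the identity and interpolation then give
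\[Y'\lesssim\|\la z\ra^{k-1}\nabla\beta\|_2\lesssim Y^{1-\frac1k}\|\beta\|_{H^k}^{\frac1k}.\]
As $\|\beta\|_{H^{N_1/2}}\lesssim(\eps\eps_1)^{1/2}$, the first claim follows. For the others we use $\nabla\widehat f_s=e^{it\omega_s}(\nabla+itv_s)\widehat u_s$, the boundedness of $\widehat\beta$, and $\|zG\|_2^2\le\|G\|_2\||z|^2G\|_2$ with $G=\widetilde P_\lambda\beta$.
\cbdu

In the bilinear estimates below we keep only frequencies in $[T^{-10},CT^\delta]$. There are $O(\log T)$ of them, and $L\lap1$. Higher frequencies are negligible by (\ref{high}). For $\lambda<T^{-10}$, Bernstein's inequality bounds $\lambda^{-1}P_\lambda u$ and $S(t)P_\lambda Xf$ in $L^\infty$ by $\eps_1T^\sigma\lambda^{2/3}$, and gains a factor $\lambda$ on an output of frequency $\lambda$. So the omitted terms are $O(\eps_1^2T^{-5})$.

Telescoping over dyadic times, (\ref{boot}) and (\ref{Z}) give
\begin{equation}\label{atoms}
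f(t)=\sum_{1\le2^i\lesssim T}F^{(i)},\qquad\|F^{(i)}\|_2\lesssim\eps_12^{-0.61i},\qquad\|F^{(i)}\|_Z\lesssim\eps_12^{\sigma i}.
\end{equation}

\begin{Lemma}\label{le-Lp}
For $t\sim T$ we have
\begin{equation}\label{Lp}
\|u\|_4\lap\eps_1T^{-\frac12},\qquad\|u\|_6\lap\eps_1T^{-\frac{11}{18}+\sigma},\qquad\sum_\lambda\la\lambda\ra^3\|P_\lambda u\|_\infty\lap\eps_1T^{-\frac56+\sigma}.
\end{equation}
If $m$ is null, then $\|S(t)\cB_m(f,f)\|_4\lap\eps_1^2T^{-\frac32+\frac34\sigma}$.
\end{Lemma}
\pf
The bounds (\ref{Lp}) follow from (\ref{lin-decay}), (\ref{atoms}) and interpolation, as does $\|u\|_8\lap\eps_1T^{-2/3+\sigma}$. In the factor of the null form which carries $\Theta$, write $u=u'+u''$, where $u'$ comes from the terms of (\ref{atoms}) with $2^i\le T^{3/4}$. Then
\begin{align*}
\|\Theta(D)P_\lambda u'\|_\infty&\lap\eps_1\lambda^{-\frac13}T^{-1+\frac34\sigma},\\
\|\Theta(D)P_\lambda u''\|_8&\lap\eps_1(T^{-0.45})^{\frac14}(\lambda^{-\frac13}T^{-1+\sigma})^{\frac34}.
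\end{align*}
We pair these with $\|u\|_4$ and $\|u\|_8$ respectively. The powers of $\lambda$ are absorbed by $L^2$, and $\frac23+\frac34+\frac{0.45}4>1.52$.
\cbdu

\begin{Lemma}\label{le-nf}
Let $t\sim T$ and $m_0=-id\alpha$. Then
\begin{gather}
\|\cB_{m_0}(f,f)\|_2\lap\eps_1^2T^{-1},\qquad\sum_\lambda\|P_\lambda S(t)\cB_{m_0}(f,f)\|_\infty\lesssim\eps_1^2T^{-1.6},\label{nf1}\\
\|\cD(f-\cB_{m_0}(f,f))\|_2\lesssim\eps_1^2T^{-1.61}.\label{nf2}
\end{gather}
If $m$ has size $1+L$ and is supported in $\lambda_1\sim\lambda_2$, then
\begin{equation}\label{cubic}
\|\cB_m(\cD f,f)\|_2+\|\cB_m(f,\cD f)\|_2\lap\eps_1^2T^{-2+\frac34\sigma}.
\end{equation}
Finally, for all $t'\le t$,
\begin{equation}\label{rate}
\|f(t)-e^{\mu(t-t')\Delta}f(t')\|_2\lesssim\eps_1^2\la t'\ra^{-0.61}.
\end{equation}
\end{Lemma}
\pf
The symbol $m_0$ has size $1$, so (\ref{nf1}) follows from (\ref{Lp}). By Lemma \ref{le-div}, $\cD f=Q'+Q''$ with
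\[Q'=\cB_{d\alpha\Phi_\mu}(f,f),\qquad Q''=\cB_{d\alpha'\cdot\Xi}(f,f).\]
The first term is a null form. To the second we apply (\ref{ibp-x}), noting that $d\alpha'$ has size $L$ and its divergence has size $L/\lambda_1$. Bernstein's inequality gives
\[\|S(t)P_\lambda Xf\|_3+\lambda^{-1}\|P_\lambda u\|_3\lesssim\|f\|_Z.\]
Placing the other factor in $L^6$, we obtain
\[\|Q''\|_2\lap\eps_1^2T^{-1-\frac{11}{18}+2\sigma},\qquad\text{hence}\qquad\|Q''\|_2\lesssim\eps_1^2T^{-1.61}.\]
Now (\ref{cubic}) follows from an $L^4\times L^4$ estimate for $Q'$ and an $L^2\times L^\infty$ estimate for $Q''$. Since $i\Phi_\mu m_0=d\alpha\Phi_\mu$, (\ref{ibp-t}) gives (\ref{nf2}). Duhamel's formula yields (\ref{rate}); on $[0,1]$ we simply use $\|\cD f\|_2\lesssim\eps_1^2$.
\cbdu

On $[T,2T]$ we shall compare $f$ with $e^{\mu(t-T/2)\Delta}f(T/2)$. Multiply the symbol $e^{-\mu(t-T/2)|\xi|^2}$ by a smooth cutoff in $t/T$ supported in $[\frac34,3]$, and expand it in a Fourier series. We obtain, uniformly in $\mu$,
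\begin{equation}\label{freeze}
e^{\mu(t-T/2)\Delta}=\sum_{k\in\mathbb Z}e^{ikt/T}p_k(D),\qquad|\xi|^j|\nabla^jp_k|\lesssim_j\la k\ra^{-10}.
\end{equation}
Apply Lemma \ref{le-tri} to each $p_k(D)f(T/2)$, moving $e^{ikt/T}$ onto $h$. The remaining part of $f$ is $O(\eps_1T^{-0.61})$ in $L^2$. For it we place $S(t)h$ in $L^{5/2}_tL^\infty_z$ and the dual function in $L^{5/3}_tL^2_z$, at a cost $\lap T^{0.6}$. Hence, for $m$ and $h$ as in Lemma \ref{le-tri},
\begin{equation}\label{tri-f}
\|P\cB_m(f,h)\|_*\lap\eps_1T^{\sigma-c_0}\|h\|_+.
\end{equation}

\subsection{Higher order energy estimates for the nonlinear system}

In this subsection we also allow $I=[0,T']\subset[0,1]$, with $T=1$. Lemma \ref{le-weight}, interpolation on unit balls, and (\ref{Lp}) give, for $j\le3$,
\begin{equation}\label{point}
|\nabla^j\beta|\lesssim\eps_1\la z/T\ra^{-99},\qquad|\nabla^j\beta|\lesssim g:=\eps_1T^{-0.8}\la z/T^{1.1}\ra^{-2}.
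\end{equation}
We isolate the two caustic parts of the solution:
\[\beta_\pm=\sum_{T^{-1/2}\le\lambda\le T^{\delta/20}}\chi(\theta_\pm(D)/\theta_0)P_\lambda\beta,\qquad\beta_\circ=\beta-\beta_+-\beta_-.\]
The next lemma is proved in Section \ref{sec-app}. It is essential that it has no loss of $T^{C\delta}$.

\begin{Lemma}\label{le-M}
For $\iota=\pm$ there is a Lipschitz function $M_\iota(t,q)$ on $I\times\R$, with $0\le M_\iota\lesssim\eps_1$, such that $w_\iota=\partial_qM_\iota$ satisfies
\begin{gather*}
w_\iota\lesssim\eps_1,\qquad|\partial_tM_\iota|\lesssim T^{\frac\delta{20}}w_\iota,\qquad|\partial_qw_\iota|\lesssim w_\iota,\qquad w_\iota(t,q+q')\lesssim\la q'\ra^2w_\iota(t,q),\\
|\nabla\beta_\circ|+|\nabla\beta_\iota|+\eps_1^{-1}T^{0.1}g^2\lesssim w_\iota(t,n_\iota\cdot z).
\end{gather*}
\end{Lemma}

We regard $M_\iota$ and $w_\iota$ as functions of $(t,z)$, through $q=n_\iota\cdot z$.

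\begin{Lemma}\label{le-energy}
Under (\ref{boot}) we have $\|\beta(t)\|_{H^N}\lesssim\eps\la t\ra^{\frac{\delta N}2+1}$.
\end{Lemma}
\pf
\emph{Step 1: localization.} Cover the circle by finitely many sectors $\Gamma$ of aperture much less than $\theta_0$. For $\nu=(K,s,\Gamma)$, with $K\ge1$ dyadic, let $\phi_\nu$ be the part of $\beta$ with frequency $K$, direction in $\Gamma$, and $\nabla\times\phi_\nu=s\Lambda\phi_\nu$. It is defined by a smooth multiplier. Put $E=\sum_\nu K^{2N}\|\phi_\nu\|_2^2$, so that $\|\beta\|_{H^N}^2\sim E+\|\beta\|_2^2$. Write $\nu'\sim\nu$ if the frequencies are comparable and the sectors are neighbors.

Let $\beta_<$ be the part of $\beta$ at frequencies below a small multiple of $K$. Bony's decomposition of (\ref{pert}) gives
\begin{equation}\label{para}
\cD\phi_\nu+s(\partial_x+\beta_<\cdot\nabla)\Lambda\phi_\nu=\sum_{\nu'\sim\nu}\cT(\nabla\beta,\phi_{\nu'})+R_\nu.
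\end{equation}
Here $\cT$ denotes any bilinear multiplier supported in $|\eta|\ll K\sim|\zeta|$ whose derivatives of order $j$ are $O(K^{1-j})$. In $R_\nu$ both factors have frequency $\gtrsim K$. The nonlinearity consists of two derivatives of $\beta\otimes\beta$, so
\[\|R_\nu\|_2\lesssim K^2\|P_{\gtrsim K}\beta\|_\infty\|P_{\gtrsim K}\beta\|_2.\]
We use (\ref{para}) only for $K\ge K_*=C_*T^{\delta/2}$, with $C_*$ large. By (\ref{boot}),
\begin{equation}\label{rem}
\sum_{K\ge K_*}K^{2N}\|R_\nu\|_2^2\lesssim\eps_1^2T^{-200}(E+\eps^2).
\end{equation}

Let $w>0$ satisfy $w(z+z')\lesssim\la z'\ra^8w(z)$. We say that an operator is $O(K^rw)$ if its value on $\phi$ is bounded pointwise by $CK^rw\,(K^2\la Kz\ra^{-30}*|\phi|)$. Its bilinear form is then bounded by $CK^r\|w'\phi\|_2\|w''\phi'\|_2$ for any factorization $w=w'w''$ into such weights. From the kernels we see that $\cT(A,\cdot)=O(Kw)$ if $|A|\lesssim w$. Likewise, the commutator of a multiplier of size $K^r$ at frequency $K$ with a function whose gradient is $O(w)$ is $O(K^{r-1}w)$.

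\emph{Step 2: the weighted energy.} Call $\nu$ $\iota$-critical if $\Gamma$ meets $\{|\theta_\iota|\le\theta_0/4\}$. Let $M_\nu$ and $w_\nu$ be the sums of $M_\iota$ and of $w_\iota$ over those $\iota$ for which $\nu$ is not $\iota$-critical. There is always at least one such $\iota$. Put
\[\varrho_\nu=1-sC_0M_\nu,\qquad D_\nu=K\|w_\nu^{1/2}\phi_\nu\|_2^2,\qquad D_\nu'=\mu K^2\|\phi_\nu\|_2^2,\]
where $C_0$ is large and $C_0\eps_1\ll1$. We differentiate $\la\varrho_\nu\phi_\nu,\phi_\nu\ra$ in time.

The term $s\partial_x\Lambda$ contributes
\[C_0\la[M_\nu,i\omega(D)]\phi_\nu,\phi_\nu\ra=-C_0\sum_\iota{\rm Re}\la w_\iota(n_\iota\cdot v)(D)\phi_\nu,\phi_\nu\ra+O(C_0K^{-1}D_\nu).\]
By (\ref{cone}), near the spectrum of $\phi_\nu$ we can write $n_\iota\cdot v=p^2$, with $p$ smooth and $p\sim K^{1/2}$. We commute one factor $p(D)$ with $w_\iota$, and use $\|w_\iota^{1/2}\phi_\nu\|_2\lesssim K^{-1/2}\|w_\iota^{1/2}p(D)\phi_\nu\|_2$. For $C_*$ large, the contribution is at most $-2cC_0D_\nu$, with $c>0$ independent of $C_0$.

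The term with $\partial_t\varrho_\nu$ is $O(C_0T^{\delta/20}K^{-1}D_\nu)$. The resistivity gives at most $-cD_\nu'+O(C_0K^{-1}D_\nu)$. The term $s\beta_<\cdot\nabla\Lambda$ gives, up to sign, the quadratic form of
\[\varrho_\nu[\beta_<^j,\partial_j\Lambda]+[\varrho_\nu,\partial_j\Lambda]\beta_<^j.\]
The first operator has the form $\varrho_\nu\cT(\nabla\beta,\cdot)$, and the second is $O(C_0\eps_1Kw_\nu)$. Altogether,
\begin{equation}\label{en}
\begin{split}
\frac d{dt}\la\varrho_\nu\phi_\nu,\phi_\nu\ra+cC_0D_\nu+cD_\nu'\le&\ \sum_{\nu'\sim\nu}{\rm Re}\la\varrho_\nu\cT(\nabla\beta,\phi_{\nu'}),\phi_\nu\ra\\
&+C\|R_\nu\|_2\|\phi_\nu\|_2.
\end{split}
\end{equation}
The terms in which $\nu'$ has frequency below $K_*$ are $O(K_*\eps^2)$, and there are boundedly many of them. In the other terms we insert $\beta=\beta_\circ+\beta_++\beta_-$. By Lemma \ref{le-M} each resulting term is $O(D_\nu+D_{\nu'})$, uniformly in $C_0$, with one exception: the term with $\beta_\iota$ when $\nu$ or $\nu'$ is $\iota$-critical.

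\emph{Step 3: the exceptional terms.} In these terms all three frequencies are close to one critical line. Let $A$ be the part of $\beta_\iota$ with frequency $\lambda$ and helicity $s_1$, and let $s'$ be the helicity of $\nu'$. Then $|A|\lesssim g$. If $s=s'$, Lemma \ref{le-geo} shows that $\Phi$ has size and modulus $\sim\lambda K$. If $s\ne s'$, it has size and modulus $\sim K^2$. Let $\cS_A$ be obtained from $\cT(\nabla A,\cdot)$ by dividing the symbol by $i\Phi$. Since $\lambda^{-1}\le T^{1/2}$, we have $\cS_A=O(g)$ if $s=s'$, and $\cS_A=O(\lambda K^{-1}g)$ otherwise.

The time derivative of $\la\varrho_\nu\cS_A\phi_{\nu'},\phi_\nu\ra$ equals the exceptional term plus the following errors.
\begin{itemize}
\item The commutator of $\partial_t+s\partial_x\Lambda$ with $\varrho_\nu$ gives an operator $O(C_0Kw_\nu g)$. We factor the weight as $w_\nu^{1/2}\cdot w_\nu^{1/2}g$ and use $w_\nu g^2\lesssim\eps_1^2T^{-0.1}w_{\nu'}$.
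\item The resistive terms give $O(\mu K^2g)$.
\item The quadratic terms in the equation of $A$, and the terms $\cT$ in (\ref{para}), give $O(Kg^2)$.
\item The terms $\beta_<\cdot\nabla\Lambda$ give $O(\lambda Kg^2)$ if $s\ne s'$. Let $s=s'$. The two truncations $\beta_<$ differ by $O(K^{-1}g)$. So, up to $O(Kg^2)$, these terms give the operator
\[s\big(\partial_j\Lambda\,\beta_<^j\varrho_\nu\cS_A-\varrho_\nu\cS_A\,\beta_<^j\partial_j\Lambda\big).\]
It is $O(\la\lambda\ra Kg^2)$, because $[\partial_j\Lambda,\beta_<^j\varrho_\nu]=O(Kg)$, $[\partial_j\Lambda,\cS_A]=O(\lambda Kg)$ and $[\beta_<^j,\cS_A]=O(K^{-1}g^2)$.
\item The remainders give at most $\|g\|_\infty(\|R_\nu\|_2\|\phi_{\nu'}\|_2+\|R_{\nu'}\|_2\|\phi_\nu\|_2)$, up to a constant.
\end{itemize}
Recall that $g^2\lesssim\eps_1T^{-0.1}\min(w_\nu,w_{\nu'})$. After summation in $\lambda$, the first four items therefore contribute $O(C_0\eps_1(D_\nu+D_{\nu'}+D_\nu'+D_{\nu'}'))$.

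\emph{Step 4: summation.} Multiply (\ref{en}) by $K^{2N}$, sum over $K\ge K_*$, and subtract the corrections of Step 3. The resulting energy $\widetilde E$ equals $(1+O(C_0\eps_1))\sum_{K\ge K_*}K^{2N}\|\phi_\nu\|_2^2$. Choose $C_0$ large and then $\eps_1$ small. All the terms $D_\nu,D_\nu'$ are absorbed, and (\ref{rem}) gives
\[\frac d{dt}\widetilde E\lesssim\eps_1T^{-100}(E+\eps^2)+K_*^{2N+1}\eps^2.\]
The frequencies below $K_*$ contribute $O(K_*^{2N}\eps^2)$ to $E$. Thus, if $t_0$ is the left endpoint of $I$,
\[\sup_IE\le(1+C\eps_1)E(t_0)+C\eps^2T^{\delta N+2}.\]
Iteration over dyadic intervals proves the lemma.
\cbdu

\subsection{Uniform Sobolev estimate and weighted estimate}

\begin{Lemma}\label{le-Z}
Under (\ref{boot}) we have $\|\beta(t)\|_{H^{N_1}}+\la t\ra^{-\sigma}\|f(t)\|_Z\lesssim\eps_2$.
\end{Lemma}
\pf
For $t\le1$ this follows from Lemmas \ref{le-weight} and \ref{le-energy}. On $I=[T,T']$ write $f=f^\flat+f^\sharp$, where $f^\flat=e^{\mu(t-T)\Delta}f(T)$. By (\ref{Z}) and telescoping, it suffices to prove
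\begin{equation}\label{incr}
\|f^\sharp\|_{H^{N_1}}\lesssim\eps_2T^{-\frac{c_0}2},\qquad\|f^\sharp\|_Z\lesssim\eps_2T^\sigma\qquad\text{on }I.
\end{equation}

By Lemma \ref{le-energy} and $N=3N_1$, we have $\|(1-P)f\|_{H^{N_1+10}}\lesssim\eps T^{-100}$. Let $h=\la D\ra^{N_1}Pf^\sharp$ and $h^\flat=\la D\ra^{N_1}Pf^\flat$. Then
\[\cD h=P\cB_m(f,h+h^\flat)+O_{L^2}(\eps T^{-50}),\qquad m=c\,\la\xi\ra^{N_1}\la\zeta\ra^{-N_1}.\]
Since $\lambda_2\sim L$, the symbol $m$ has size $\lambda_0^2$. It contains the factor $\eta\wedge\zeta$, so (\ref{tri-f}) applies. Lemma \ref{le-duh} gives $\|h^\flat\|_+\lap\eps_1$ and
\[\|h\|_+\lap\eps_1T^{\sigma-c_0}(\|h\|_++\eps_1)+\eps T^{-49}.\]
The norm $\|h\|_+$ is finite because $h\in C^1(I;L^2)$. Absorbing it gives the first bound in (\ref{incr}).

For the second bound we differentiate (\ref{profile}) in $\xi$:
\[X\cB_c(f,f)=\cB_c(f,Xf)+\cB_{\nabla_\xi c}(f,f)+it\cB_{c\nabla_\xi\Phi}(f,f).\]
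By Lemma \ref{le-div} and (\ref{sizes}), $c\nabla_\xi\Phi=m_1\Phi_\mu+m_2\Xi$, where $m_1=d\alpha\nabla_\xi\Phi$ has size $\lambda_1$ and the matrix $m_2=d\,\nabla_\xi\Phi\otimes\alpha'$ has size $\lambda_1L$. Put $\cN=t\cB_{m_1}(f,f)$. Then (\ref{ibp-t}) and (\ref{ibp-x}) yield
\[X\cB_c(f,f)=\cD\cN+\mathcal L(Xf)+\mathcal E,\]
with
\begin{align*}
\mathcal L(Y)&=\cB_c(f,Y)+\cB_{m_2}(f,Y)-\cB_{m_2}(Y,f),\\
\mathcal E&=\cB_{\nabla_\xi c-\nabla_\eta\cdot m_2-m_1}(f,f)-t\cB_{m_1}(\cD f,f)-t\cB_{m_1}(f,\cD f).
\end{align*}
The first symbol in $\mathcal E$ has size $L$, and $|\xi|m_1$ is null. Hence Lemma \ref{le-Lp} and (\ref{cubic}) give
\begin{equation}\label{sources}
\|\mathcal E\|_2\lap\eps_1^2T^{-1+\frac34\sigma},\qquad\|\cN\|_2\lap\eps_1^2,\qquad\|S(t)\Lambda\cN\|_4\lap\eps_1^2T^{-\frac12+\frac34\sigma}.
\end{equation}
Each symbol in $\mathcal L$ contains the factor $\eta\wedge\zeta$ and has size $L\lambda_Y$, where $\lambda_Y$ is the frequency of $Y$. An $L^4\times L^4$ estimate therefore shows that $\mathcal L(P\cN)$ obeys the same bound as $\mathcal E$. Moreover, the symbols of $\Lambda^{1/3}\mathcal L\Lambda^{-1/3}$ have size
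\[L\lambda_0^{\frac13}\lambda_Y^{\frac23}\lesssim L^{\frac53}\min(\lambda_0,\lambda_Y)^{\frac13}.\]
So (\ref{tri-f}) applies to them, after exchanging $\eta$ and $\zeta$ in the last term.

Now let $h=\Lambda^{1/3}P(Xf^\sharp-\cN)$ and $h^\flat=\Lambda^{1/3}PXf^\flat$. Then
\[Xf=\Lambda^{-\frac13}(h+h^\flat)+P\cN+(1-P)Xf,\]
and the last term is negligible by (\ref{high}). The commutator $[\cD,X]$ is the multiplier $-2\mu\xi$, and we treat it as the source $\mu^{1/2}\Lambda G$ in Lemma \ref{le-duh}. By direct integration and by (\ref{rate}),
\[\mu^{\frac12}\|\Lambda^{\frac13}f^\flat\|_{L^2(I;L^2)}\lesssim\|\Lambda^{-\frac23}f(T)\|_2,\qquad\mu^{\frac12}\|\Lambda^{\frac13}Pf^\sharp\|_{L^2(I;L^2)}\lesssim\eps_1^2.\]
Thus $\|h^\flat\|_+\lap\eps_1T^\sigma$. Using (\ref{sources}) we obtain
\[\|h\|_+\lap\eps_1T^{\sigma-c_0}(\|h\|_++\eps_1T^\sigma)+\eps_1^2T^{\frac34\sigma}.\]
Again $h\in C^1(I;L^2)$, and $\delta\ll\sigma\ll c_0$. Hence $\|h\|_+\lesssim\eps_1^2T^\sigma$. Together with (\ref{sources}), (\ref{high}) and Hardy's inequality, this proves the second bound in (\ref{incr}).
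\cbdu

\subsection{Finishing the proof of Theorem \ref{thm-main}}\label{sec-finish}
Let $\mu>0$. The supremum of the left side of (\ref{boot}) is continuous in $T_*$, and it is $O(\eps)$ at $T_*=0$. Take $\eps_1=C'\eps$. Lemma \ref{le-Z} and (\ref{rate}) improve (\ref{boot}) to $C(\sqrt{C'}\eps+C'^2\eps^2)$. This is less than $\eps_1/2$ if $C'$ is large and $\eps_0$ is small. By Lemma \ref{le-energy} and a continuity argument, the solution is global and (\ref{boot}) holds for all time. This gives (i), and (\ref{Lp}) gives (ii).

For two solutions with resistivities $\mu,\mu'\ge0$, the difference $\bar\beta=\beta^\mu-\beta^{\mu'}$ satisfies
\[\frac d{dt}\|\bar\beta\|_2^2\lesssim\|\nabla^2\beta^{\mu'}\|_\infty\|\bar\beta\|_2^2+|\mu-\mu'|\,\|\Delta\beta^{\mu'}\|_2\|\bar\beta\|_2,\]
since $(\nabla\times\bar\beta)\times B^\mu$ is orthogonal to $\nabla\times\bar\beta$. This proves uniqueness. It also shows that $\beta^\mu$ converges in $L^2$, locally uniformly in time, as $\mu\to0$. By Lemma \ref{le-energy} the convergence holds in $H^{N-1}$. The limit solves (\ref{pert}) with $\mu=0$ and inherits (i), (ii) and (\ref{rate}). For $\mu=0$, (\ref{rate}) says that $f(t)$ converges in $L^2$ at the rate $\eps^2t^{-0.61}$, which gives (iii). Finally, (iv) follows from the convergence on bounded time intervals and the uniform decay (ii).
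\cbdu

\section{Auxiliary estimates to obtain Lemma \ref{le-tri}}\label{sec-aux}

At the point $z$, a localized wave oscillates with the frequencies $\eta$ for which $v_{s_1}(\eta)=z/t$. We first show that a ray $z=z_0+tv_{s_2}(\zeta)$ is rarely in resonance with them. For small $\gamma>0$ let
\[\mathcal K_\gamma=\{(\eta,\zeta):\ \gamma^2\le|\xi|,|\eta|,|\zeta|\le\gamma^{-1},\ \ |\eta_1|+|\zeta_1|\ge\gamma^6\}.\]
Let $\mathcal J(\gamma,\rho,\zeta^0,z_0)$ be the set of $\tau\in[\frac12,3]$ for which some $(\eta,\zeta)\in\mathcal K_\gamma$ satisfies
\[|\zeta-\zeta^0|+|\Phi|+|z_0+\tau\Xi|\le\rho.\]

\begin{Lemma}\label{le-ray}
There is an absolute constant $C_1\ge10$ such that $|\mathcal J(\gamma,\gamma^{C_1},\zeta^0,z_0)|\lesssim\gamma^{10}$ for all small $\gamma$ and all $\zeta^0,z_0$.
\end{Lemma}
\pf
Fix $\gamma$. We claim that for $\rho$ small enough none of the sets $\mathcal J$ contains an interval of length $\gamma^{10}$. Otherwise compactness gives $\zeta$, $z_0$ and an interval of values $\tau$, for each of which there is $\eta$ with
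\[(\eta,\zeta)\in\mathcal K_\gamma,\qquad\Phi=0,\qquad v_{s_1}(\eta)=v_{s_2}(\zeta)+z_0/\tau.\]
Lemma \ref{le-geo} excludes $z_0=0$. So there are infinitely many such $\eta$, and they satisfy $n\cdot v(\eta)=e$ for a fixed unit vector $n\perp z_0$ and a fixed number $e$.

Write $\eta=r(\cos\varphi,\sin\varphi)$, $p=\cos\varphi$ and $k=\zeta_1\cos\varphi+\zeta_2\sin\varphi$. Expanding the identity $(\omega_{s_1}(\eta)+\omega_{s_2}(\zeta))^2=\xi_1^2|\xi|^2$ and dividing by $r$, we find
\begin{equation}\label{poly}
\begin{split}
2p(pk+\zeta_1)r^2+\big(p^2|\zeta|^2+4p\zeta_1k+\zeta_1^2-2s_1p\,\omega_{s_2}(\zeta)\big)r&\\
+\,2\zeta_1(p|\zeta|^2+\zeta_1k)&=0.
\end{split}
\end{equation}
Also $n\cdot v(\eta)=rG(\varphi)$, where $G$ is a nonzero $\pi$-periodic trigonometric polynomial.

If $e\ne0$, then $r=e/G(\varphi)$, and infinitely many angles occur. Multiplying (\ref{poly}) by $G^2$ gives a trigonometric polynomial which must vanish identically. Its $\pi$-periodic part is $eG\,(p^2|\zeta|^2+4p\zeta_1k+\zeta_1^2)$, so the last factor vanishes identically. Taking $p=0$ gives $\zeta_1=0$, and then $\zeta=0$, a contradiction.

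If $e=0$, only finitely many angles occur. For one of them all three coefficients of (\ref{poly}) vanish. If $p\zeta_1=0$, the middle coefficient gives $p=\zeta_1=0$, which is excluded in $\mathcal K_\gamma$. Otherwise $k=-\zeta_1/p$ and $p^2|\zeta|^2=\zeta_1^2$, so $|k|=|\zeta|$. Then $\zeta$ is parallel to $\eta$ and $\zeta_1=pk=-\zeta_1$, again a contradiction. The claim is proved.

We now use three facts from \cite{BCR}. Sets defined by first order formulas in polynomial inequalities are semi-algebraic. The members of a semi-algebraic family of subsets of $\R$ have a bounded number of components. A positive semi-algebraic function of $\gamma>0$ is bounded below by a power of $\gamma$ near $0$. We apply the last fact to the supremum of those $\rho\le1$ for which the claim holds. It follows that $\mathcal J(\gamma,\gamma^{C_1},\zeta^0,z_0)$ has boundedly many components, each of length at most $\gamma^{10}$.
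\cbdu

\medskip

\noindent\textbf{Proof of Lemma \ref{le-tri}:}
We may assume that $T$ is large and that $\|F\|_Z=\|h\|_+=1$. Let $w$ be a dual function with $\|w\|_-\le1$. Fix the signs and the dyadic frequencies, all of which are $\lesssim T^\delta$. Put $\ell'=\min(\lambda_0,\lambda_2)$ and $A=L^{5/3}\ell'^{1/3}$. Note that $\ell'\lambda_1\sim\ell L$. The terms with $\ell<T^{-10}$ are negligible, because of the factor $\ell'^{1/3}$ or the bound $\|S(t)P_{\lambda_1}F\|_\infty\lesssim\lambda_1^{5/3}$.

\emph{Step 1: reductions.} Multiplication by $1_I$ is bounded on $H^{1/2-\delta}$. So we may replace $w$ by the Fourier series of $1_Iw$, and the integral over $I$ by an integral against a smooth cutoff $\chi_1(t/T)$ supported in $[\frac T2,3T]$. The modes of $w$ with $|k|>T^3$ contribute $\lap T^{-1/2}$, by H\"older's inequality. For the remaining modes $\sum\la k\ra^{1+2\delta}\|w_k\|_2^2\lap1$. Thus $h$ and $w$ satisfy the same bounds, and (\ref{free}) applies to both.

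The expansion (\ref{series}) translates $h$ and $w$, but not $F$. Except at one point of Step 4, it therefore suffices to estimate
\[\mathcal I(U)=A\Big|\iint\chi_1(t/T)\,UV\overline W\,dz\,dt\Big|,\]
where $U=S(t)P_{\lambda_1}F$, $V=S(t)P_{\lambda_2}h$ and $W=S(t)P_{\lambda_0}w$.

We record two bounds, valid for any free wave $U$ of frequency $\lambda_1$ whose $L^2$ norm is at most a power of $T$. The first is
\begin{equation}\label{I1}
\mathcal I(U)\lap A\,T^{0.6}(\ell/L)^{\frac12}\|U(0)\|_2.
\end{equation}
It follows from the Strichartz estimate if $\ell\sim L$, and from the bilinear estimate if $\ell\ll L$. Secondly, if $|\Phi|\ge\Omega$ on the spectra of $U,V,W$, then
\begin{equation}\label{I2}
\mathcal I(U)\lap A\,T(T\Omega)^{-\frac12}\sup_{t\sim T}\|U\|_\infty+T^{-10}.
\end{equation}
This is trivial if $T\Omega\le T^\delta$. Otherwise the modes of $h$ and $w$ with $|k|\le T\Omega/4$ give a negligible time integral, and the other modes have norm $\lap T^{1/2}(T\Omega)^{-1/2}$ in $L^2_{t,z}$.

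\emph{Step 2: very low frequencies and distant data.} Suppose $\ell\le T^{-0.55}$. If $\ell=\lambda_1$, then (\ref{I1}) and (\ref{Z}) give $\mathcal I\lap T^{0.6}\ell^{7/6}\le T^{-0.04}$. If $\ell=\ell'$, then (\ref{lin-decay}) gives $\mathcal I\lap T^{1/6}\ell^{1/3}\le T^{-1/60}$.

Assume from now on that $\ell\ge T^{-0.55}$, and set
\[R=T^{0.62}\ell^{\frac12}\lambda_1^{-\frac13}\lap T^{0.62},\qquad F'=\chi(z/R)\widetilde P_{\lambda_1}F.\]
By (\ref{Z}), $\|\widetilde P_{\lambda_1}F-F'\|_2\lesssim R^{-1}\lambda_1^{-1/3}$ and $\|F'\|_1\lap\lambda_1^{-1/3}$. By (\ref{I1}), the difference contributes $\lap T^{-0.02}$. We are left with the waves $U_\vartheta=S(t)P_{\lambda_1,\vartheta}F'$, for which
\begin{equation}\label{amp}
\|U_\vartheta\|_\infty\lap\min\big(T^{-\frac56},\ T^{-1}\vartheta^{-\frac12}\lambda_1^{-\frac13}\big).
\end{equation}

\emph{Step 3: the caustic.} By (\ref{slab}), $U_\vartheta$ is negligible outside a slab $|x|\lap T\lambda_1+T^{0.62}$. One of $V,W$ has frequency $\sim L$. We apply the last estimate of (\ref{free}) to it, and place the other in $L^2_{t,z}$. This gives
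\begin{equation}\label{I3}
\mathcal I(U_\vartheta)\lap\ell'^{\frac13}\lambda_1^{\frac16}\vartheta^{-\frac12}+T^{-0.02}.
\end{equation}
Let $\vartheta\le\theta_0/4$, with the piece attached to the line $\iota$. Then $U_\vartheta$ is also negligible outside a slab $|n_\iota\cdot z|\lap T\lambda_1\vartheta^2+R$. Split $V$ and $W$ according to whether $|\theta_\iota|\le\theta_0$ or not. If one of them has $|\theta_\iota|>\theta_0$, then (\ref{free}) and (\ref{amp}) bound the contribution by
\[A\,\ell'^{-\frac12}\big(\vartheta^{\frac12}\lambda_1^{\frac16}+T^{-\frac13}R^{\frac12}\big)\lap\ell'^{-\frac16}\lambda_1^{\frac16}\vartheta^{\frac12}+T^{-0.02}.\]
Here we used $\ell^{1/4}(\ell'\lambda_1)^{-1/6}\sim\ell^{1/12}L^{-1/6}$. If both have $|\theta_\iota|\le\theta_0$, then $|\Phi|\gtrsim\ell L$ by Lemma \ref{le-geo}, and (\ref{I2}) gives $\lap T^{1/6}(T\ell)^{-1/2}\le T^{-0.05}$. Taking the geometric mean of this bound and (\ref{I3}), with weights $\frac35$ and $\frac25$, we conclude that
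\begin{equation}\label{I4}
\mathcal I(U_\vartheta)\lap(\vartheta\ell)^{\frac1{30}}+T^{-0.02}.
\end{equation}
For $\vartheta=1$ the same bound follows from (\ref{I3}).

\emph{Step 4: the resonant interactions.} Put $\rho=T^{-1/20}$ and define $\gamma$ by $\gamma^{C_1+1}=\rho$. If $\vartheta\le\gamma$ or $\ell\le\gamma$, then (\ref{I4}) suffices. So assume $\vartheta,\ell\ge\gamma$, which gives $\|U_\vartheta\|_\infty\lap T^{-1}\gamma^{-1}$.

Consider first the part cut off by $\chi(\eta_1/\gamma^6)\chi(\zeta_1/\gamma^6)$. Here we use the vanishing of $m$ instead of (\ref{series}). The dyadic piece of $m$ can be written as $\eta_1m'+\zeta_1m''$, where $m',m''$ are supported in a ball of radius $CT^\delta$ in $\R^4$ and have $H^3$ norms $\lap\gamma^{-4}$. Their Fourier transforms obey the same bound in $L^1$. The multiplier $\eta_1\chi(\eta_1/\gamma^6)$ has norm $O(\gamma^6)$ on every $L^p$. Hence this part contributes $\lap\gamma^{6-4-1}=\gamma$.

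The complementary cutoff is a sum of two products of such multipliers in $\eta_1$ and $\zeta_1$. We absorb them into $U_\vartheta$ and $V$, so that the spectra now lie in $\mathcal K_\gamma$. Decompose $U_\vartheta=\sum U_Q$ and $V=\sum V_{Q'}$ smoothly, over frequency squares of side $\rho$. For a given pair only the part $W_{Q+Q'}$ of $W$, made of boundedly many squares, matters. There are $\lap\rho^{-4}$ pairs. By (\ref{I2}), those on which $|\Phi|\ge\rho$ contribute in total
\[\lap\rho^{-4}\gamma^{-1}(T\rho)^{-\frac12}\le T^{-0.2}.\]
Call the other pairs resonant.

Since $R+\rho^{-1}\ll\rho T$, integration by parts shows that $U_Q$ is negligible outside
\[E_Q=\{(t,z):\ T/2\le t\le3T,\ |z-tv_{s_1}(\eta_Q)|\le C\rho T\},\]
where $\eta_Q$ is the center of $Q$. The map $v$ is at most four-to-one, and its Jacobian is $\gtrsim\gamma$ on these squares. So the sets $E_Q$ have overlap $O(\gamma^{-1})$. Let $E(Q')$ be the union of the $E_Q$ over the squares resonant with $Q'$. By the Cauchy-Schwarz inequality the resonant pairs contribute
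\begin{equation}\label{CS}
\begin{split}
&\lap T^{-1}\gamma^{-1}\Big(\sum_{Q,Q'}\iint_{E_Q}|V_{Q'}|^2\Big)^{\frac12}\Big(\sum_{Q,Q'}\iint_{E_Q}|W_{Q+Q'}|^2\Big)^{\frac12}\\
&\lap T^{-\frac12}\gamma^{-2}\Big(\sum_{Q'}\iint_{E(Q')}|V_{Q'}|^2\Big)^{\frac12}.
\end{split}
\end{equation}

Let $S(t)G$ be a free wave with spectrum in $Q'$. Up to a negligible error, its restriction to $E(Q')$ at time $t$ depends only on the values of $G$ at the points $z_0$ for which $z_0+tv_{s_2}(\zeta_{Q'})$ is within $C\rho T$ of that set. For such $z_0$ we have $t/T\in\mathcal J(\gamma,\gamma^{C_1},\zeta_{Q'},z_0/T)$. The unitarity of $S(t)$, Fubini's theorem and Lemma \ref{le-ray} give
\[\iint_{E(Q')}|S(t)G|^2\lesssim\gamma^{10}T\|G\|_2^2.\]
We apply this to each time mode of $V_{Q'}$ and sum over $Q'$ by orthogonality. It follows that (\ref{CS}) is $\lap\gamma^3$.

All contributions are thus $\lap\gamma^{1/30}+T^{-1/60}$. The lemma holds with $c_0=(600(C_1+1))^{-1}$.
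\cbdu

\section{Appendix: Estimates to obtain Lemma \ref{le-M}}\label{sec-app}

Fix $\iota$, and use orthonormal coordinates $(q,p)$ in space with $q=n_\iota\cdot z$. Let $V_0=10^3T^{\delta/20}$. A \emph{fast path} is a function $\tau:\R\to I$ with Lipschitz constant at most $V_0^{-1}$. Define
\[G(t,q)=\sup_{|n_\iota\cdot z-q|\le1}\big(|\nabla\beta_\circ|+|\nabla\beta_\iota|\big)(t,z)+\eps_1T^{-1.5}\la q/T^{1.1}\ra^{-2}.\]

\begin{Lemma}\label{le-path}
For every fast path, $\int_\R G(\tau(q),q)\,dq\lesssim\eps_1$.
\end{Lemma}
\pf
The last term of $G$ is harmless. By (\ref{point}), so are the region $|q|\ge T^{1.1}$ and the case of bounded $T$. In the remaining region we may discard any term which is $O(\eps_1T^{-1.2})$ in $L^\infty$. This removes the frequencies above $T^{\delta/20}$. It also removes those below $T^{-1/2}$, since $\|\nabla P_\lambda\beta\|_\infty\lesssim\eps_1T^\sigma\lambda^{8/3}$.

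Let $T^{-1/2}\le\lambda\le T^{\delta/20}$. The cutoffs defining $\beta_\circ$ and $\beta_\iota$ leave only pieces $P_{\lambda,\vartheta}$ attached to the line $\iota$. Smooth multipliers of order zero do not affect the estimates below, so we suppress them and replace the gradient by a factor $\lambda$. By Lemma \ref{le-nf},
\[f(t)=e^{\mu(t-T/2)\Delta}f(T/2)+\cB_{m_0}(f,f)+r(t),\]
where
\[\|r(T)\|_2+\|\cD r\|_{L^1(I;L^2)}\lesssim\eps_1T^{-0.61}.\]
The middle term is discarded by (\ref{nf1}). By (\ref{freeze}), the first term is a rapidly convergent sum of constant profiles $p_k(D)f(T/2)$, with unimodular coefficients. Let $F$ be one of them, without its factor $\la k\ra^{-10}$. By (\ref{atoms}), (\ref{Z}) and interpolation,
\[\|\la\lambda z\ra^{0.95}\widetilde P_\lambda F\|_2\lesssim\eps_1\la\lambda\ra\sum_i2^{(\sigma-0.03)i}\lesssim\eps_1\la\lambda\ra.\]
Interpolate once more, with the $H^{N_1}$ bound. The restrictions $F_j$ of $\widetilde P_\lambda F$ to $\la\lambda z\ra\sim2^j$ then satisfy
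\begin{equation}\label{Fj}
\|F_j\|_2\lesssim\eps_1\la\lambda\ra^{-50}2^{-0.9j}.
\end{equation}

\emph{The small terms.} We first treat $r$ and the $F_j$ with $2^j>\lambda T^{0.65}$. With the factor $\lambda$, the latter have total $L^2$ norm $O(\eps_1T^{-0.585})$. For $\mu'\in[0,1]$ let $U=1_{t\ge t'}S(t)e^{\mu'(t-t')\Delta}P_\lambda H$. We claim that
\begin{equation}\label{flux}
\iint|U(\tau(q),q,p)|^2\,dp\,dq\lesssim\|H\|_2^2.
\end{equation}
Take the Fourier transform in $p$ and compose the resulting operator with its adjoint. The kernel is an integral over the frequency $k$ dual to $q$, with phase
\[(q-q')k\mp(\tau(q)-\tau(q'))\omega.\]
Since $|\partial_k\omega|\le V_0/2$, the phase is not stationary, and the kernel is $O(\lambda\la\lambda(q-q')\ra^{-2})$. Schur's test proves (\ref{flux}).

We apply (\ref{flux}) also to translates and derivatives of $H$. Sobolev's inequality then controls, in $L^2(dq)$, the supremum which appears in $G$. By Duhamel's formula and the Cauchy-Schwarz inequality on $|q|\le T^{1.1}$, the small terms contribute $\lap\eps_1T^{0.55-0.585}$, which is acceptable.

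\emph{The main terms.} Let $2^j\le\lambda T^{0.65}$, so that $F_j$ is supported in $|z|\lesssim T^{0.65}$. Note that a fast path meets a moving slab $\{|q-at|\le R\}$, with $|a|\le V_0/2$, in a set of values $q$ of length $O(R)$.

Suppose $\vartheta\le2^{-j/10}$. By (\ref{slab}), $S(t)P_{\lambda,\vartheta}F_j$ is negligible outside $|q|\lesssim T\lambda\vartheta^2+T^{0.66}$. Also $\lambda\|F_j\|_1\lesssim2^j\|F_j\|_2$. By (\ref{kernel}), the contribution is at most a constant times
\[2^j\|F_j\|_2\big(\lambda\vartheta^{\frac32}+T^{-0.34}\vartheta^{-\frac12}\big).\]
By (\ref{Fj}), the first term sums over $\vartheta$ to $O(\eps_1\lambda\la\lambda\ra^{-50}2^{-j/20})$, which is summable in $j$ and $\lambda$. The second is $\lap\eps_1T^{0.065-0.34+1/6}\le\eps_1T^{-0.1}$.

Suppose $\vartheta>2^{-j/10}$. Split the annulus $|\xi|\sim\lambda$ smoothly into the $O(2^{j/2})$ regions
\[n_\iota\cdot v(\xi)=\lambda2^{-j/2}(i+O(1)),\qquad i\in\mathbb Z,\]
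with multipliers $\Pi_i$. Their kernels decay rapidly at the scale $2^{j/2}/\lambda$, while $F_j$ is supported at the scale $2^j/\lambda$. The Cauchy-Schwarz inequality in $z$ and in $i$ gives
\[\lambda\sum_i\|\Pi_iF_j\|_1\lesssim2^j\sum_i\|\Pi_iF_j\|_2+\|F_j\|_2\lesssim2^{\frac{5j}4}\|F_j\|_2.\]
By integration by parts in the direction $n_\iota$, the wave $S(t)P_{\lambda,\vartheta}\Pi_iF_j$ is negligible outside the moving slab
\[|q\mp t\lambda2^{-j/2}i|\lesssim T\lambda2^{-j/2}+T^{0.66}.\]
By (\ref{kernel}), the total contribution of these waves is at most a constant times
\[\vartheta^{-\frac12}2^{\frac{5j}4}\|F_j\|_2\big(\lambda2^{-\frac j2}+T^{-0.34}\big).\]
The first term sums over $\vartheta$ to $O(\eps_1\lambda\la\lambda\ra^{-50}2^{-j/10})$, which is again summable. The second is $\lap\eps_12^{0.4j}T^{-0.34}\lap\eps_1T^{-0.08}$.
\cbdu

\medskip

\noindent\textbf{Proof of Lemma \ref{le-M}:}
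Define
\[M^0(t,q)=\sup\Big\{\int_{-\infty}^qG(\tau(q'),q')\,dq':\ \tau\text{ is a fast path with }\tau(q)=t\Big\}.\]
By Lemma \ref{le-path}, $0\le M^0\lesssim\eps_1$. Continuing a path by a constant shows that $\partial_qM^0\ge G$ in the sense of measures. Continuing it linearly shows that
\[M^0(t,q)\le M^0(t',q+V_0|t-t'|).\]
Let $M_\iota$ be the convolution of $M^0$ with $\la q\ra^{-2}$. Then $w_\iota$ is the convolution of $\la q\ra^{-2}$ with a positive measure of mass $O(\eps_1)$. This gives the bounds for $w_\iota$, $\partial_qw_\iota$ and $w_\iota(t,q+q')$. The last display passes to $M_\iota$ and yields $|\partial_tM_\iota|\le V_0w_\iota$. Finally,
\[w_\iota(t,q)\gtrsim\int_{|q'-q|\le1}G(t,q')\,dq',\]
and the required lower bound follows from the definitions of $G$ and $g$.
\cbdu

\begin{thebibliography}{99}

\bibitem{ADFL} M. Acheritogaray, P. Degond, A. Frouvelle, and J.-G. Liu. \emph{Kinetic formulation and global existence for the Hall-magneto-hydrodynamics system}. Kinet. Relat. Models, 4, 2011.

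\bibitem{Al} S. Alinhac. \emph{The null condition for quasilinear wave equations in two space dimensions I}. Invent. Math., 145, 2001.

\bibitem{BKS} H. Bae, K. Kang, and J. Shin. \emph{On the regularity of magneto-vorticity field and the global existence for the Hall magnetohydrodynamic equations}. arXiv:2409.15847, 2024.

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy. \emph{Real Algebraic Geometry}. Springer, 1998.

\bibitem{Bo} J. Bourgain. \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations I}. Geom. Funct. Anal., 3, 1993.

\bibitem{CDL} D. Chae, P. Degond, and J.-G. Liu. \emph{Well-posedness for Hall-magnetohydrodynamics}. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 31, 2014.

\bibitem{Dai} M. Dai. \emph{Global existence of 2D electron MHD near a steady state}. arXiv:2306.13036, 2023.

\bibitem{Dai2} M. Dai. \emph{Ill-posedness of $2\frac12$D electron MHD}. arXiv:2411.00120, 2024.

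\bibitem{DIPP} Y. Deng, A. D. Ionescu, B. Pausader, and F. Pusateri. \emph{Global solutions of the gravity-capillary water-wave system in three dimensions}. Acta Math., 219, 2017.

\bibitem{Doi} S. Doi. \emph{On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions}. J. Math. Kyoto Univ., 34, 1994.

\bibitem{GMS} P. Germain, N. Masmoudi, and J. Shatah. \emph{Global solutions for 2D quadratic Schr\"odinger equations}. J. Math. Pures Appl., 97, 2012.

\bibitem{GNT} S. Gustafson, K. Nakanishi, and T.-P. Tsai. \emph{Scattering theory for the Gross-Pitaevskii equation in three dimensions}. Commun. Contemp. Math., 11, 2009.

\bibitem{HLRRW} J. Hickman, F. Linares, O. G. Ria\~no, K. M. Rogers, and J. Wright. \emph{On a higher dimensional version of the Benjamin-Ono equation}. SIAM J. Math. Anal., 51, 2019. arXiv:1901.04817.

\bibitem{JO1} I.-J. Jeong and S.-J. Oh. \emph{On the Cauchy problem for the Hall and electron magnetohydrodynamic equations without resistivity I: illposedness near degenerate stationary solutions}. Ann. PDE, 8, 2022.

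\bibitem{JO2} I.-J. Jeong and S.-J. Oh. \emph{Wellposedness of the electron MHD without resistivity for large perturbations of the uniform magnetic field}. arXiv:2402.06278, 2024.

\bibitem{KPV} C. E. Kenig, G. Ponce, and L. Vega. \emph{The Cauchy problem for quasi-linear Schr\"odinger equations}. Invent. Math., 158, 2004.

\bibitem{Sh} J. Shatah. \emph{Normal forms and quadratic nonlinear Klein-Gordon equations}. Comm. Pure Appl. Math., 38, 1985.

\bibitem{St} L. R. O. Storey. \emph{An investigation of whistling atmospherics}. Philos. Trans. Roy. Soc. London Ser. A, 246, 1953.

\bibitem{Wa} F. Waleffe. \emph{The nature of triad interactions in homogeneous turbulence}. Phys. Fluids A, 4, 1992.

\end{thebibliography}

\end{document}
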